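\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\PR}{{\bf Prob}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\ccal}{\mathcal{C}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\ncal}{\mathcal{N}}
\newcommand{\ocal}{\mathcal{O}}
\newcommand{\pcal}{\mathcal{P}}
\newcommand{\scal}{\mathcal{S}}
\newcommand{\tcal}{\mathcal{T}}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{prop}{{\sc Proposition}}
\newtheorem{cor}[prop]{{\sc Corollary}}
\newtheorem{lem}[prop]{{\sc Lemma}}

\title[Large deviations for zeros in any dimension]
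{Large deviations and hole probabilities for zeros of
$P(\phi)_2$ random sections in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an LDP (large deviations principle) of speed $N^{m+1}$ for the
zero currents of random sections of $L^N$, where $L$ is a big line bundle
on a projective manifold of dimension $m$. The rate function is given by
the Monge--Amp\`ere energy, and is common to the Gaussian ensembles, the
$P(\phi)_2$ ensembles and a class of ensembles with independent
coefficients. On $\CP^1$ this removes the regularity and kinetic
admissibility hypotheses from the theorem of Feng and Zelditch. When $L$ is
ample we also find the exact exponential rate of the probability that the
zeros miss a given compact set, and prove an LDP and an equidistribution
theorem conditional on that event.
\end{abstract}

\maketitle

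This article is about the large deviations of the normalized zero current
\begin{equation}\label{ZS}
Z_s:=\frac1N\,[s=0]
\end{equation}
of a random holomorphic section $s$ of the $N$th power of a line bundle
$L\to X$. For Gaussian polynomials in one variable, Zeitouni and Zelditch
\cite{ZZ} proved an LDP of speed $N^2$. Feng and Zelditch \cite{FZ} carried
it over to the $P(\phi)_2$ ensembles under three hypotheses on the
underlying measure: the Bernstein--Markov property, regularity of its
support, and an $L^2$ Bernstein inequality for the kinetic term. We keep
only the first hypothesis, and we replace $\ocal(1)\to\CP^1$ by any big
line bundle in any dimension $m$. For ample bundles we then treat the hole
event, on which the zeros avoid a prescribed set. Its probability cannot be
read off from the LDP, since the currents vanishing near a given nonempty
set form a set with empty interior.

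The theorem of \cite{ZZ} has been extended to compact Riemann surfaces
\cite{Z2}, to real Gaussian and exponential coefficients \cite{Bu,GhZ}, and
to general independent coefficients with stretched exponential tails
\cite{BZ}. After the work of Ghosh and Nishry \cite{GN} in the plane, Dinh,
Ghosh and Wu \cite{DGW} found the hole probability and the conditional
distribution of Gaussian zeros on a compact Riemann surface, and Wu and Xie
\cite{WX} gave an error term. These results are one-dimensional, and they
start from a formula for the joint density of the zeros. In higher
dimension, Shiffman, Zelditch and Zrebiec \cite{SZZ} showed that $N^{m+1}$
is the right order for hole probabilities, and Zhu \cite{Zh} computed the
constant for $SU(m+1)$ polynomials and polydiscs of radius at least one.
The higher-dimensional LDP and the higher-dimensional hole event are posed
as Problems 4.13 and 4.14 in the survey of Marinescu and Vu \cite{MV}.

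We begin by fixing notation. Let $X$ be a connected projective manifold of
dimension $m\ge1$, and let $L$ be a big line bundle with a smooth Hermitian
metric $h$. No sign condition is placed on the Chern form $\theta$ of $h$.
Put
\[
\pcal_N=H^0(X,L^N),\qquad d_N=\dim\pcal_N,\qquad
r_N=2Nd_N\sim\frac{2\vol(L)}{m!}\,N^{m+1}.
\]
We write $dd^c=\frac i\pi\partial\dbar$ and $\theta_u=\theta+dd^cu$. Let
$\PSH$ be the set of quasi-plurisubharmonic $u\not\equiv-\infty$ with
$\theta_u\ge0$, in the $L^1$ topology. The currents $\theta_u$ make up the
weakly compact convex set $\tcal$ of positive closed $(1,1)$-currents in
$c_1(L)$. For $s\in\pcal_N\setminus\{0\}$ we abbreviate $|s|_{h^N}$ to
$|s|$. By the Poincar\'e--Lelong formula,
\[
Z_s=\theta_{u_s},\qquad u_s:=\frac1N\log|s|.
\]

Fix a compact non-pluripolar set $K\subset X$. Its extremal function $V_K$
is the upper semicontinuous regularization of
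$\sup\{u\in\PSH:u\le0\text{ on }K\}$. If $u=V_K+O(1)$, one says that $u$
has minimal singularities, and its Monge--Amp\`ere energy is
\begin{equation}\label{ENERGY}
\ecal(u)=\frac1{(m+1)\vol(L)}\sum_{j=0}^m\int_X(u-V_K)\,
\theta_u^j\wedge\theta_{V_K}^{m-j},
\end{equation}
with the non-pluripolar products of \cite{BEGZ}. For general $u$,
$\ecal(u)\in[-\infty,\infty)$ is the infimum of $\ecal(v)$ over the
$v\ge u$ with minimal singularities. Two functionals on $\tcal$ will occur:
\begin{equation}\label{RATE}
I(\theta_u)=\sup_X(u-V_K)-\ecal(u),\qquad
J(\theta_u)=\max_Ku-\ecal(u).
\end{equation}
Here $\sup_X(u-V_K)$ is the least $c$ with $u\le V_K+c$. If $K$ is regular,
in the sense that $V_K\le0$ on $K$, then $I=J$.

An ensemble is a sequence of probability measures $\gamma_N$ on $\pcal_N$,
given for large $N$, and $\PR_N$ denotes the law of $Z_s$. It satisfies the
LDP with speed $r_N$ and rate function $I$ if
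\[
\limsup_{N\to\infty}\frac{\log\PR_N(\ccal)}{r_N}\le-\inf_\ccal I,\qquad
\liminf_{N\to\infty}\frac{\log\PR_N(O)}{r_N}\ge-\inf_OI
\]
for all closed $\ccal$ and all open $O$ in $\tcal$.

\subsection{Statement of results}

Let $\|s\|_K=\max_K|s|$, and let $\lambda_N$ be the Lebesgue measure on
$\pcal_N$ that gives mass one to $\{\|s\|_K\le1\}$. For real $f\in C(X)$
put
\[
B_N(f)=\{s\in\pcal_N:|s|\le e^{Nf}\text{ on }X\}.
\]
We call an ensemble $\gamma_N=p_N\lambda_N$ {\it tame} (relative to $h$ and
$K$) if
\begin{itemize}
\item[(T1)] $\int p_N^q\,d\lambda_N\le e^{o(r_N)}$ for every $q>1$;
\item[(T2)] $\int_{B_N(f)}p_N^{-q}\,d\lambda_N\le e^{o(r_N)}$ for every
$q>0$ and every $f\in C(X)$ that is negative on $K$;
\item[(T3)] $r_N^{-1}\log\gamma_N\{\|s\|_K>e^{\ep N}\}\to-\infty$ for every
$\ep>0$.
\end{itemize}

\begin{maintheo}\label{LDP}
Let $L$ be big and let $K$ be compact and non-pluripolar. For every tame
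ensemble, $\{\PR_N\}$ satisfies the LDP on $\tcal$ with speed $r_N$ and the
rate function $I$ of \eqref{RATE}. This function is convex and lower
semicontinuous, and it vanishes only at the equilibrium current
$\theta_{V_K}$.
\end{maintheo}

To obtain tame ensembles, let $\nu$ be a probability measure on $K$ with the
Bernstein--Markov property
\begin{equation}\label{BM}
\|s\|_K\le M_N\|s\|_{L^2(\nu)}\quad(s\in\pcal_N),\qquad\log M_N=o(N).
\end{equation}
As in \cite{FZ}, the $P(\phi)_2$ ensemble has density proportional to
$e^{-S(s)}$, where
\begin{equation}\label{ACTION}
S(s)=\kappa\int_X|\nabla s|^2\,d\nu+\int_XP(|s|^2)\,d\nu .
\end{equation}
Here $\kappa\ge0$, $P$ is a nonconstant real polynomial with positive
leading coefficient, $\nabla$ is induced by any smooth connection on $L$,
and one-forms are measured in any Riemannian metric. The Gaussian ensemble
is the case $\kappa=0$, $P(x)=x$.

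\begin{maintheo}\label{TAME}
Assume \eqref{BM}. The following ensembles are tame, and hence satisfy the
LDP of Theorem \ref{LDP}.
\begin{itemize}
\item[(a)] Every $P(\phi)_2$ ensemble \eqref{ACTION}.
\item[(b)] The ensemble $s=\sum a_je_j$, where $(e_j)$ is any
$L^2(\nu)$-orthonormal basis of $\pcal_N$ and the $a_j$ are independent
copies of a variable $a$ with a bounded density $g$ on $\C$, provided that
for some $\delta>0$
\begin{equation}\label{SMALL}
\int_{|z|\le\delta}g(z)^{-q}\,d^2z<\infty\quad\text{for all }q>0,
\end{equation}
and that
\begin{equation}\label{TAIL}
\lim_{t\to\infty}\frac{\log\PR(|a|>t)}{(\log t)^{m+1}}=-\infty .
\end{equation}
\end{itemize}
\end{maintheo}

Theorems \ref{LDP} and \ref{TAME} answer Problem 4.13 of \cite{MV} for zero
divisors. To recover the theorems of \cite{FZ}, take $\ocal(1)\to\CP^1$, so
that $r_N\sim2N^2$. A set $K$ that is non-thin at each of its points is
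regular, and then $I=J$. If $\mu=\theta_u$ and $\int u\,\theta=0$, the
Green's potential of \cite{ZZ,FZ} is $U_h^\mu=2u$, and
$\ecal(u)=\frac12\int u\,d\mu+\text{const}$. Therefore
\[
2I(\mu)=-\frac12\int U_h^\mu\,d\mu+\sup_KU_h^\mu+\text{const},
\]
which is their rate function. Condition \eqref{SMALL} is taken from
\cite{BZ}. Condition \eqref{TAIL} replaces the hypothesis
$g(z)\le Ce^{-c|z|^\rho}$ of that paper, and it cannot be weakened
(Corollary \ref{KAC}).

We turn to holes. For a nonempty compact set $F\subset X$ put
\begin{gather*}
H_N(F)=\{s\in\pcal_N:s\text{ has no zero on }F\},\qquad
\ncal_F=\{N\ge1:H_N(F)\ne\emptyset\},\\
\tcal_F=\{T\in\tcal:F\cap\supp T=\emptyset\},\qquad
c(F)=\inf_{\tcal_F}J .
\end{gather*}
Let $I_F:\tcal\to[0,\infty]$ be the largest lower semicontinuous function
with $I_F\le J$ on $\tcal_F$. The set $\ncal_F$ is closed under addition,
and outside it the hole probability is zero. It need not contain all large
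integers. For instance, if $F=\mathbb{RP}^2\subset\CP^2$ and $L=\ocal(1)$,
the Borsuk--Ulam theorem and the section $z_0^2+z_1^2+z_2^2$ show that
$\ncal_F$ consists of the even integers.

\begin{maintheo}\label{HOLE}
Let $L$ be ample, let $\{\gamma_N\}$ be tame, and let $F$ be any nonempty
compact set with $\ncal_F\ne\emptyset$. Then $c(F)<\infty$ and
\[
\lim_{N\to\infty,\ N\in\ncal_F}\frac1{r_N}\log\gamma_N(H_N(F))=-c(F).
\]
Along $\ncal_F$, the laws of $Z_s$ conditioned on $H_N(F)$ satisfy the LDP
with speed $r_N$ and rate function $I_F-c(F)$. This function has exactly
one zero $T_F$.
\end{maintheo}

The theorem also covers an open hole $D$ with smooth boundary. Indeed, when
$L^N$ has no base points, Sard's theorem shows that $s|_{\partial D}$ is
transverse to the zero section for almost every $s$. If such an $s$
vanishes on $\partial D$ at some point, it also has a zero in $D$. So the
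hole events of $D$ and $\overline D$ differ by a null set.

Both rate functions have a single zero on the compact space $\tcal$, so the
Borel--Cantelli lemma gives the following.

\begin{cor}\label{EQ}
In Theorem \ref{LDP}, $Z_s\to\theta_{V_K}$ in expectation, and almost
surely under any coupling of the $\gamma_N$. In Theorem \ref{HOLE}, the
conditioned currents converge to $T_F$ along $\ncal_F$ in the same two
senses.
\end{cor}

For Gaussian and independent coefficients the first assertion is of a
familiar kind; see \cite{SZ,BL,MV}. The second assertion and the value of
the hole rate extend the corresponding theorems of \cite{DGW} to all
dimensions, as asked in Problem 4.14 of \cite{MV}. We do not obtain the
error term of \cite{WX} or a description of $T_F$ as detailed as that of
\cite{DGW}. Real coefficients and common zeros of several sections are not
considered here.

No joint density of zeros is used in the proofs. Its place is taken by the
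theorem of Berman and Boucksom \cite{BB} on the volume of $B_N(f)$, from
which we deduce that nearly all sections in $B_N(f)$ have nearly the same
zero current (Proposition \ref{VOLUME}). As in \cite{FZ,BZ}, the
non-Gaussian part of the density is then seen to be negligible. Theorem
\ref{HOLE} needs two more steps. The upper bound comes from an entropy
inequality, which bounds the volume of a set of sections by the energy of
their mean potential (Proposition \ref{ENTROPY}). The lower bound comes
from perturbing one dominant zero-free section, as in \cite{ST,SZZ}. To get
the exact constant, that section must have nearly prescribed modulus, and
we construct it by adapting the method of Duval and Sibony \cite{DS} and
Guedj \cite{Gu} (Proposition \ref{APPROX}).

\subsection{Two examples: $SU(m+1)$ and Kac--Hammersley}

Let $L=\ocal(1)\to\CP^m$. On $\C^m$ a section is a polynomial $p$, with
$|s|=|p|e^{-N\phi}$, and we write $u=v-\phi$ with $v$ psh. Suppose that
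$\phi$ is invariant under the unit torus. An invariant $v$ is determined by
its Legendre transform
\[
v^*(y)=\sup_{z\in(\C^*)^m}\Big(\sum y_i\log|z_i|-v(z)\Big),\qquad
y\in\Delta=\Big\{y_i\ge0,\ \sum y_i\le1\Big\}.
\]
If $v_1-\phi$ and $v_2-\phi$ are invariant and bounded, then
\cite[\S2]{BBn}
\begin{equation}\label{TORIC}
\ecal(v_1-\phi)-\ecal(v_2-\phi)=-m!\int_\Delta(v_1^*-v_2^*)\,dy .
\end{equation}
Averaging over the torus does not decrease $\ecal$, which is concave and
upper semicontinuous. If $v$ is pluriharmonic on a ball or polydisc
centered at $0$, its average equals $v(0)$ there.

First take $\phi=\frac12\log(1+|z|^2)$ and $K=\CP^m$, so that $V_K=0$. The
Gaussian ensemble of the Fubini--Study volume is the $SU(m+1)$ ensemble.

\begin{cor}\label{BALL}
For the $SU(m+1)$ ensemble, and for every tame ensemble with the same $h$
and $K$, the ball $F=\{|z|\le r\}$, $r>0$, satisfies
\begin{multline*}
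\lim_{N\to\infty}\frac{\log\gamma_N(H_N(F))}{N^{m+1}}\\
=-\frac1{(m-1)!}\int_0^1
\big(2t\log r-t\log t-(1-t)\log(1-t)\big)^+\,t^{m-1}\,dt .
\end{multline*}
The conditional limit is $T_F=dd^cv_r$ on $\C^m$, with $v_r$ as defined
below.
\end{cor}

\begin{proof}
With $t=\sum y_i$ we have
$2\phi^*(y)=\sum y_i\log y_i+(1-t)\log(1-t)$ and
\[
\sigma(y):=\sup_{|z|\le r}\sum y_i\log|z_i|
=t\log r+\frac12\sum y_i\log\frac{y_i}t .
\]
Define $v_r$ by $v_r^*=\max(\phi^*,\sigma)$. It is the largest invariant psh
function that is $\le\phi$ on $\C^m$ and $\le0$ on $F$, and it vanishes on
$F$ because $v_r^*(0)=0$. If $\theta_u\in\tcal_F$ and $\max u=0$, the
average of $u+\phi$ is $\le v_r$. Hence $c(F)\ge-\ecal(v_r-\phi)$. The
competitors $v_{r'}-\phi$ with $r'\downarrow r$ give equality and identify
$T_F$. Now apply \eqref{TORIC}, noting that $t$ has density $mt^{m-1}$
under $m!\,dy$ and that $r_N\sim2N^{m+1}/m!$.
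\end{proof}

Next let $\nu$ be Haar measure on the unit torus $K$, and subtract a
constant from $\phi$ so that $\phi=0$ on $K$. The monomials are then
orthonormal, \eqref{BM} holds with $M_N=\sqrt{d_N}$, and
$V_K+\phi=\log^+\max|z_i|$.

\begin{cor}\label{KAC}
Let the coefficients of $\sum_{|\alpha|\le N}a_\alpha z^\alpha$ be
independent, with a common bounded density satisfying \eqref{SMALL}. Then
the LDP of Theorem \ref{LDP} holds if and only if \eqref{TAIL} does.
\end{cor}

\begin{proof}
Sufficiency is Theorem \ref{TAME}. Let $\ccal_\ep$ be the closed set of
currents that vanish on the open polydisc of radius $e^\ep$. If
$\theta_u\in\ccal_\ep$ and $\max_Ku=0$, the average of $u+\phi$ is at most
$\log^+(e^{-\ep}\max|z_i|)$. So $I=J\ge\ep m/(m+1)$ on $\ccal_\ep$, by
\eqref{TORIC}. Suppose that
$\PR(|a|>t_k)\ge\exp(-C(\log t_k)^{m+1})$ for some $t_k\to\infty$, and take
$N=\lfloor(\log t_k)/(2\ep)\rfloor$. For large $k$, the event that
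$|a_0|>t_k$ and all other $|a_\alpha|\le1$ forces $Z_s\in\ccal_\ep$. Its
probability is at least $\exp(-(C(2\ep)^{m+1}+o(1))N^{m+1})$. For small
$\ep$ this violates the upper bound of the LDP.
\end{proof}

\section{Proof of Theorem \ref{LDP}}

For $f\in C(X)$ let $\hat f$ be the largest element of $\PSH$ below $f$. It
has minimal singularities. For a Borel set $A\subset\pcal_N$ write
\[
\Lambda_N(A)=\frac1{r_N}\log\lambda_N(A),\qquad\text{so that}\qquad
\Lambda_N(e^{cN}A)=\Lambda_N(A)+c .
\]
We use the following known facts.

\begin{itemize}
\item[(F1)] The sets $\{u\in\PSH:|\sup_Xu|\le M\}$ are compact, and
$u\mapsto\theta_u$ induces a homeomorphism $\PSH/\R\to\tcal$. For
$f\in C(X)$, the function $u\mapsto\sup_X(u-f)$ is continuous (Hartogs'
lemma). For $v\in\PSH$, the set $\{u\le v\}$ is closed. See \cite{GZ}.

\item[(F2)] The energy is nondecreasing, concave and upper semicontinuous
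on $\PSH$, and $\ecal(u+c)=\ecal(u)+c$. See \cite[\S2]{BEGZ} and
\cite[\S2]{BBGZ}.

\item[(F3)] If $v$ has minimal singularities, $u\le v$ and $u\ne v$, then
$\ecal(u)<\ecal(v)$. Indeed, replacing $u$ by $\max(u,v-1)$, we may assume
that $u$ has minimal singularities. The cocycle formula, which is
\eqref{ENERGY} with an arbitrary base point, bounds $\ecal(v)-\ecal(u)$
below by a positive multiple of $\int(v-u)\theta_u^m$. If this integral
vanishes, then $v\le u$ by the domination principle \cite[\S2]{BEGZ}.

\item[(F4)] The set $K\cap\{V_K>0\}$ is pluripolar \cite{BT}. Every
pluripolar set lies in $\{w=-\infty\}$ for some $w\in\PSH$ with
$\ecal(w)>-\infty$ \cite[\S2]{BBGZ}.

\item[(F5)] For every $f\in C(X)$, $\Lambda_N(B_N(f))\to\ecal(\hat f)$.
This is \cite[Theorem A]{BB} for the two weighted sets $(X,he^{-2f})$ and
$(K,h)$. It requires no regularity of $K$.
\end{itemize}

Each $u\in\PSH$ is the limit of a decreasing sequence $f_j\in C(X)$. For
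any such sequence we have $u\le\hat f_j\le f_j$. Hence, by (F2) and the
compactness of $K$,
\begin{equation}\label{DECR}
\hat f_j\downarrow u,\qquad\ecal(\hat f_j)\downarrow\ecal(u),\qquad
\max_Kf_j\downarrow\max_Ku .
\end{equation}

\begin{prop}\label{VOLUME}
{\rm(a)} If $\scal\subset\PSH$ is closed and uniformly bounded above, then
\[
\limsup_{N\to\infty}\Lambda_N\{s\ne0:u_s\in\scal\}\le\sup_\scal\ecal .
\]
{\rm(b)} If $f\in C(X)$ and $O\subset\tcal$ is an open set containing
$\theta_{\hat f}$, then
\[
\limsup_{N\to\infty}\Lambda_N\{s\in B_N(f)\setminus\{0\}:Z_s\notin O\}
<\ecal(\hat f).
\]
\end{prop}

\begin{proof}
(a) Let $a>\sup_\scal\ecal$ be real, and choose $M$ with
$\ecal(\hat0)-M<a$. The sections with $\sup_Xu_s<-M$ lie in $B_N(-M)$,
whose volume is at most $e^{ar_N}$ for large $N$ by (F5). The set
$\scal_M=\scal\cap\{\sup_Xu\ge-M\}$ is compact. By \eqref{DECR}, for each
$u\in\scal_M$ there is $f\in C(X)$ with $\sup_X(u-f)<0$ and
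$\ecal(\hat f)<a$. The first of these conditions is open in $u$, so
finitely many $f$ serve for all of $\scal_M$. The remaining sections
therefore lie in finitely many balls $B_N(f)$, each of volume at most
$e^{ar_N}$ for large $N$.

(b) Apply (a) to $\scal=\{u\in\PSH:u\le\hat f,\ \theta_u\notin O\}$. We may
assume that $\sup_\scal\ecal>-\infty$. Since
$\ecal(u)\le\ecal(\hat0)+\sup_Xu$, a maximizing sequence stays in some
$\scal_M$, and the supremum is attained. As $\hat f\notin\scal$, it is
smaller than $\ecal(\hat f)$ by (F3).
\end{proof}

Tameness enters only through the next lemma. By a cone we mean a Borel
subset of $\pcal_N\setminus\{0\}$ invariant under $\C^*$.

\begin{lem}\label{TRANSFER}
Let $\{\gamma_N\}$ be tame, let $\Gamma_N\subset\pcal_N$ be cones, and let
$f\in C(X)$. Along any sequence $N\to\infty$,
\begin{align*}
\limsup r_N^{-1}\log\gamma_N(\Gamma_N)
&\le\limsup\Lambda_N(\Gamma_N\cap\{\|s\|_K\le1\}),\\
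\liminf r_N^{-1}\log\gamma_N(\Gamma_N)
&\ge\liminf\Lambda_N(\Gamma_N\cap B_N(f))-\max_Kf .
\end{align*}
\end{lem}

\begin{proof}
By H\"older's inequality and (T1),
$\gamma_N(A)\le e^{o(r_N)}\lambda_N(A)^{1-1/q}$ for every Borel set $A$.
Take $A=\Gamma_N\cap\{\|s\|_K\le e^{\ep N}\}$, which is the dilate of
$\Gamma_N\cap\{\|s\|_K\le1\}$ by $e^{\ep N}$. The rest of $\Gamma_N$ is
negligible by (T3). Letting $q\to\infty$ and $\ep\to0$ gives the first
inequality.

For the second, put $c=\max_Kf+\ep$ and $A=\Gamma_N\cap B_N(f-c)$. Then
$\Lambda_N(A)=\Lambda_N(\Gamma_N\cap B_N(f))-c$. H\"older's inequality and
(T2) give
\[
\lambda_N(A)^{1+1/q}\le\gamma_N(A)
\Big(\int_Ap_N^{-q}\,d\lambda_N\Big)^{1/q}\le e^{o(r_N)}\gamma_N(A),
\]
and again we let $q\to\infty$ and $\ep\to0$.
\end{proof}

The following lemma is what allows $K$ to be irregular.

\begin{lem}\label{RELAX}
The function $I$ is nonnegative, convex and lower semicontinuous, and it
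vanishes only at $\theta_{V_K}$. Moreover $I\le J$, and $\inf_OI=\inf_OJ$
for every open $O\subset\tcal$.
\end{lem}

\begin{proof}
The function $u\mapsto\sup_X(u-V_K)$ is convex, and it is lower
semicontinuous by (F1). By (F2), $I$ has both properties. If we normalize
$u$ by $\sup_X(u-V_K)=0$, then $I(\theta_u)=-\ecal(u)\ge-\ecal(V_K)=0$, and
(F3) settles the case of equality. The inequality $I\le J$ follows from
$u-\max_Ku\le V_K$.

Let $\theta_u\in O$ have finite energy, with $u$ normalized as above. By
(F4) there is $w\le0$ of finite energy that equals $-\infty$ on
$K\cap\{V_K>0\}$. For $0<t<1$ the function $u_t=(1-t)u+tw$ is $\le0$ at
every point of $K$. By concavity,
\[
J(\theta_{u_t})\le-\ecal(u_t)\le(1-t)I(\theta_u)-t\,\ecal(w).
\]
Since $\theta_{u_t}\in O$ for small $t$, we get $\inf_OJ\le I(\theta_u)$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{LDP}}

Let $\ccal\subset\tcal$ be closed. If $\|s\|_K\le1$ and $Z_s\in\ccal$, then
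$u_s$ lies in the closed set
$\scal=\{u\le V_K,\ \theta_u\in\ccal\}$. On this set
$\ecal(u)\le-I(\theta_u)\le-\inf_\ccal I$. Proposition \ref{VOLUME}(a) and
Lemma \ref{TRANSFER} give the upper bound.

Let $O$ be open and $\theta_u\in O$, and take $f_j$ as in \eqref{DECR}. For
large $j$ we have $\theta_{\hat f_j}\in O$. Then (F5) and Proposition
\ref{VOLUME}(b) show that
\[
\Lambda_N\big(B_N(f_j)\cap\{Z_s\in O\}\big)\to\ecal(\hat f_j).
\]
By Lemma \ref{TRANSFER},
$\liminf r_N^{-1}\log\PR_N(O)\ge\ecal(\hat f_j)-\max_Kf_j$. The right side
tends to $-J(\theta_u)$ as $j\to\infty$. Lemma \ref{RELAX} now gives the
lower bound and the stated properties of $I$. \qed

\section{Large deviations for Lagrangians and for independent coefficients}

In this section we prove Theorem \ref{TAME}. We write $d=d_N$, and note
that $d\log d$ and $d\log M_N$ are $o(r_N)$. Note also that (T1) holds as
soon as $\sup p_N\le e^{o(r_N)}$.

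\subsection{The $P(\phi)_2$ ensembles}

Write $p_N=e^{-S}/\mathcal Z_N$. There are $c,C>0$ with $P(x)\ge cx-C$ for
$x\ge0$. The kinetic term is nonnegative, so \eqref{BM} gives
\begin{equation}\label{COERCIVE}
S(s)\ge c_N\|s\|_K^2-C,\qquad c_N=cM_N^{-2}.
\end{equation}
Since $\lambda_N\{\|s\|_K\le t\}=t^{2d}$, we have
$\int e^{-a\|s\|_K^2}d\lambda_N=d!\,a^{-d}$ for $a>0$. Hence
$\mathcal Z_N\le e^Cd!\,c_N^{-d}=e^{o(r_N)}$.

An upper bound for $S$ is needed only on the balls $B_N(f)$ with $f<0$ on
$K$, and this is why no Bernstein inequality is required. For such an $f$
there is $\ep>0$ with $f\le-2\ep$ on a neighborhood $U$ of $K$. Choose
finitely many coordinate balls, relatively compact in $U$, whose concentric
halves cover $K$. Take them so small that near the closure of each there is
a holomorphic frame $e$ of $L$ with $e^{-\ep}\le|e|_h\le1$. If
$s=Ge^N\in B_N(f)$, then $|G|\le e^{-\ep N}$ on the ball. By Cauchy's
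estimates,
\[
|s|+|\nabla s|\le C_fNe^{-\ep N}\quad\text{on }K .
\]
Thus $S\le P(0)+1$ on $B_N(f)$ for large $N$. It follows that
$p_N\ge e^{-o(r_N)}$ on $B_N(f)$. This set has volume at most one, so (T2)
holds.

The same bound and (F5) give
$\liminf r_N^{-1}\log\mathcal Z_N\ge\ecal(\hat f)$. By \eqref{DECR} and
Lemma \ref{RELAX}, the supremum of $\ecal(\hat f)$ over the $f$ that are
negative on $K$ is at least $-\inf_\tcal J=0$. So
$\log\mathcal Z_N=o(r_N)$, and \eqref{COERCIVE} gives (T1). Finally,
\[
\gamma_N\{\|s\|_K>e^{\ep N}\}\le
\mathcal Z_N^{-1}\,e^C\,d!\,(2/c_N)^d\exp\big(-\tfrac12c_Ne^{2\ep N}\big),
\]
which gives (T3).

\subsection{Independent coefficients}

In the coordinates $a_j$ write $\lambda_N=k_N\prod d^2a_j$. The Euclidean
unit ball has Euclidean volume $\pi^d/d!$, and it lies between
$\{\|s\|_K\le1\}$ and $\{\|s\|_K\le M_N\}$. Hence $\log k_N=o(r_N)$. Since
$p_N=k_N^{-1}\prod g(a_j)$ and $g$ is bounded, (T1) holds. If $f<0$ on $K$
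and $N$ is large, then $|a_j|\le\|s\|_K\le\delta$ on $B_N(f)$, so
\[
\int_{B_N(f)}p_N^{-q}\,d\lambda_N\le
k_N^{q+1}\Big(\int_{|z|\le\delta}g^{-q}\,d^2z\Big)^d=e^{o(r_N)} .
\]
This is (T2). Since $\|s\|_K\le M_N\sqrt d\,\max|a_j|$, the probability in
(T3) is at most $d\,\PR(|a|>e^{\ep N/2})$ for large $N$. So (T3) follows
from \eqref{TAIL}. \qed

\section{Large deviations on the hole event}

From now on $L$ is ample. We write $\MA(u)=\theta_u^m/\vol(L)$.

\subsection{An entropy inequality}

A limit of currents that vanish near $F$ need not vanish near $F$. For this
reason the covering argument of Proposition \ref{VOLUME} loses information
on the hole event. Averaging at a fixed $N$ does not lose it, and the next
proposition shows that the average controls the volume. Evaluation at $d_N$
points was used for hole probabilities in \cite{Ni,Zh}. The convexity
argument in the last step follows \cite[\S7]{BBGZ}.

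\begin{prop}\label{ENTROPY}
For each $M>0$ there is a sequence $\delta_N\to0$ with the following
property for large $N$. If $A\subset\{s\in\pcal_N:0<\|s\|_K\le1\}$ is
compact and $\Lambda_N(A)\ge-M$, then the mean potential
\[
u_A=\frac1{\lambda_N(A)}\int_Au_s\,d\lambda_N(s)
\]
belongs to $\PSH$, and $\Lambda_N(A)\le\ecal(u_A)+\delta_N$.
\end{prop}

\begin{proof}
Write $d=d_N$, and let $\langle\cdot\rangle$ denote the mean over $A$.
Constants may depend on $M$, but not on $N$ or $A$. Fix a smooth
$\psi\ge V_K$ with $\theta_\psi$ K\"ahler, and put $|s|_0=|s|e^{-N\psi}$.
Let $\mathbb B$ be the unit ball of the Hilbert norm
$(\int|s|_0^2\MA(\psi))^{1/2}$. Let $b_N=\sum|e_j|_0^2$, where $(e_j)$ is
an orthonormal basis. The Bergman kernel expansion \cite{Z1} gives
\begin{equation}\label{BERGMAN}
b_N/d=1+O(1/N)\quad\text{in }C^2(X).
\end{equation}
In particular we may assume that $1\le b_N\le2d$. Then
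$A\subset B_N(\psi)\subset\mathbb B\subset\sqrt{2d}\,B_N(\psi)$, and by
(F5)
\begin{equation}\label{REFBALL}
\Lambda_N(\mathbb B)\to\ecal(\psi).
\end{equation}

{\it Step 1: a crude bound for $u_A$.} Fix $x\in X$. In suitable
orthonormal coordinates, $|s(x)|_0=b_N(x)^{1/2}|z_1|$. Under the uniform
probability measure on $\mathbb B$, the coordinate $z_1$ has density at
most $d/\pi$ on the unit disc. So the mean of $|s(x)|_0^{-1}$ over
$\mathbb B$ is at most $2d$. By Jensen's inequality,
\begin{equation}\label{CRUDE}
0\le N(\psi-u_A)(x)=\big\langle\log|s(x)|_0^{-1}\big\rangle
\le\log\frac{2d\,\lambda_N(\mathbb B)}{\lambda_N(A)}\le Cr_N .
\end{equation}
Thus $u_A$ is bounded. It is an average of elements of $\PSH$ with a common
upper bound, so it lies in $\PSH$.

{\it Step 2: comparison with an ellipsoid.} The function
\[
\dcal(x_1,\dots,x_d)=|\det(e_i(x_j))|\;e^{-N\sum_ju_A(x_j)}
\]
on $X^d$ is bounded and not identically zero. Fix a point at which it is at
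least half of its supremum. There is a basis $(\ell_j)$ of $\pcal_N$ with
$\ell_j(x_i)=0$ for $i\ne j$ and $|\ell_j(x_j)|=e^{Nu_A(x_j)}$. By Cramer's
rule, $|\ell_j(y)|e^{-Nu_A(y)}$ is the factor by which $\dcal$ changes when
$x_j$ is replaced by $y$. Hence
\begin{equation}\label{LAGRANGE}
|\ell_j|\le2e^{Nu_A}\quad\text{on }X .
\end{equation}
Write $s=\sum a_j\ell_j$. Then $\log|a_j|=N(u_s-u_A)(x_j)$. This has mean
zero over $A$, and it is at most $Cr_N$ on $A$ by \eqref{CRUDE}. Therefore
\[
\langle\log|a_j|\rangle=0,\qquad
\big\langle\,\big|\log|a_j|\big|\,\big\rangle\le2Cr_N .
\]
The function $q(z)=(4\pi r_N)^{-1}|z|^{-2}\exp(-|\log|z||/r_N)$ is a
probability density on $\C$. Let $|A|$ be the Euclidean volume of $A$ in
the coordinates $a_j$. Jensen's inequality gives
$1\ge\int_A\prod q(a_j)\,d^2a_j\ge|A|\exp\sum\langle\log q(a_j)\rangle$,
and so
\[
\log|A|\le d\,\big(\log(4\pi r_N)+2C\big).
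\]
In the same coordinates, the ellipsoid
$\mathbb E=\{\sum|a_j|^2\le1/(4d)\}$ has volume $\pi^d/(d!\,(4d)^d)$. A
ratio of volumes does not depend on the coordinates, so
\begin{equation}\label{ELLIPSOID}
\Lambda_N(A)\le\Lambda_N(\mathbb E)+C\,\frac{\log N}N .
\end{equation}
By \eqref{LAGRANGE} and the Cauchy--Schwarz inequality, every nonzero
$s\in\mathbb E$ satisfies $u_s\le u_A\le\psi$. In particular
$\mathbb E\subset\mathbb B$.

{\it Step 3: the energy of the ellipsoid.} Choose the orthonormal basis
$(e_j)$ along the axes of $\mathbb E$, and let $e^{t_j}$, with $t_j\le0$,
be the lengths of the semi-axes. Put
\[
t=\frac1{Nd}\sum t_j=\Lambda_N(\mathbb E)-\Lambda_N(\mathbb B),\qquad
w_\tau=\frac1{2N}\log\sum e^{2\tau t_j}|e_j|^2 .
\]
By \eqref{REFBALL} and \eqref{ELLIPSOID}, $-C\le t\le0$. We have
$w_1=\sup_{s\in\mathbb E}u_s\le u_A$ and
$w_0=\psi+\frac1{2N}\log b_N\ge\psi$. The smooth function
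$w_{\operatorname{Re}\tau}(x)$ is $\theta$-psh jointly in
$(x,\tau)\in X\times\C$. Consequently $\tau\mapsto\ecal(w_\tau)$ is convex
\cite[\S6]{BBGZ}. By \eqref{BERGMAN},
$b_N^{-1}\MA(w_0)\le(1+C/N)\,d^{-1}\MA(\psi)$. Since every $t_j\le0$,
\[
\frac d{d\tau}\Big|_{\tau=0}\ecal(w_\tau)
=\frac1N\sum_jt_j\int_X\frac{|e_j|_0^2}{b_N}\,\MA(w_0)\ge(1+C/N)\,t .
\]
It follows that
\[
\ecal(u_A)\ge\ecal(w_1)\ge
\ecal(\psi)+\Lambda_N(\mathbb E)-\Lambda_N(\mathbb B)-C/N .
\]
Together with \eqref{REFBALL} and \eqref{ELLIPSOID}, this proves the
proposition.
\end{proof}

\subsection{Sections with no zeros on $F$}

Assume that $\ncal_F\ne\emptyset$. Taking a power if necessary, fix
$s_0\in H_{N_0}(F)$ with $L^{N_0}$ very ample, and extend it to a basis
$s_0,\dots,s_k$ of $\pcal_{N_0}$. The map $z=(s_1/s_0,\dots,s_k/s_0)$
embeds $Y=\{s_0\ne0\}$ as a closed submanifold of $\C^k$. In this
subsection put
\[
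u_0=u_{s_0},\qquad\rho=\frac1{2N_0}\log(1+|z|^2),\qquad\psi=u_0+\rho .
\]
Then $\psi$ extends smoothly to $X$, and $\omega=\theta_\psi$ is K\"ahler.
Fix $R>\max_F\rho$. The function $u_R=\max(\psi,u_0+R)\in\PSH$ is
continuous. Its current vanishes on $\{\rho<R\}$ and equals $\omega$
outside $\{\rho\le R\}$. In particular $c(F)<\infty$.

\begin{prop}\label{APPROX}
Let $\theta_u\in\tcal_F$, let $f\in C(X)$ satisfy $f\ge u$, and let
$\ep>0$. For all large $N\in\ncal_F$ there is $\sigma_N\in\pcal_N$ with
\[
u_{\sigma_N}\le f+\ep\ \text{ on }X,\qquad
u_{\sigma_N}\ge u-\ep\ \text{ on }F .
\]
\end{prop}

\begin{proof}
It is enough to obtain these bounds with a fixed multiple of $\ep$. Note
that $u$ is smooth near $F$. We may therefore replace $u$ by
$(1-t)u+tu_R$ with $t>0$ small, and $f$ by $f+\ep$. After this change the
open set $\Omega=X\setminus\supp\theta_u$ satisfies
\[
F\subset\Omega\subset\{\rho\le R\}\subset Y .
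\]
The function $v=u-u_0$ is psh on $Y$ and pluriharmonic on $\Omega$. It is
not pluriharmonic near any point of $\partial\Omega$.

{\it Step 1: a barrier.} By \cite{DG} there is a holomorphic retraction
$\pi$ onto $Y$ from a connected neighborhood of $Y$ in $\C^k$. Convolve the
psh function $v\circ\pi$ with a smooth radial probability density that is
positive exactly on the open ball of radius $\eta$. Let $\tilde v$ be the
restriction of the result to $Y$. For small $\eta$, $\tilde v$ is smooth
and psh near $\{\rho\le R+2\}$, it satisfies $\tilde v\ge v$ there, and it
equals $v$ near $F$.

Suppose that $\tilde v(y)=v(y)$. Then all spherical means of $v\circ\pi$
about $y$ of radius less than $\eta$ equal $v(y)$, so $v\circ\pi$ is
harmonic near $y$. A harmonic psh function is pluriharmonic, and hence
$y\notin\partial\Omega$. Thus $\Phi=\tilde v-v$ is positive on
$\partial\Omega$. It is lower semicontinuous on $\overline\Omega$, and
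smooth and psh on $\Omega$. Choose a regular value $2c$ of $\Phi|_\Omega$
with $0<2c<\min_{\partial\Omega}\Phi$. Then
\[
D=\{y\in\Omega:\Phi(y)<2c\}
\]
is the interior of a compact manifold with boundary contained in $\Omega$.
It is Stein, because $\rho-\log(2c-\Phi)$ is a strictly psh exhaustion. Fix
$\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ near the compact
set $\{y\in\Omega:\Phi(y)\le c\}$, which contains $F$.

{\it Step 2: a global weight.} Choose $C_0>0$ so large that
$C_0(\rho-R-1)$ is smaller than $\tilde v$ on $\{\rho\le R\}$ and larger
than $\tilde v$ on $\{\rho=R+2\}$. Let $b$ be the maximum of these two
functions on $\{\rho\le R+2\}$, and let $b=C_0(\rho-R-1)$ on the rest of
$Y$. Then $b=\tilde v$ on $\Omega$, and $b+C_0u_0$ extends to a continuous
$C_0\theta$-psh function on $X$. For small $t>0$ put
\[
\tau=\frac{tc}{3R},\qquad
W=(1-C_0t-\tau)\,u+t\,(b+C_0u_0)+\tau\psi .
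\]
We have $\theta_W\ge\tau\omega$. With $\alpha=1-C_0t-\tau+t$,
\begin{equation}\label{WEIGHT}
W=u_0+\alpha v+t\Phi+\tau\rho\quad\text{on }\Omega .
\end{equation}
Fix $t$ so small that $W\le f+\ep$ on $X$ and $W-\tau R\ge u-\ep$ on $F$.

{\it Step 3: a local section.} Since $D$ is Stein, every class in
$H^1(D,\C)$ contains a closed holomorphic one-form. Choose such forms
$\beta_1,\dots,\beta_n$ with periods in $2\pi i\Z$, whose classes are a
basis of the finite-dimensional real space $H^1(D,i\R)$. Their real parts
are exact, say $\operatorname{Re}\beta_j=dh_j$. The closed holomorphic form
$2\alpha\,\partial v$ has the exact real part $\alpha\,dv$. Its class is
therefore $\sum x_j[\beta_j]$ with $x_j\in\R$. If $\{\cdot\}$ denotes the
fractional part, the form $2N\alpha\,\partial v-\sum\{Nx_j\}\beta_j$ has
periods in $2\pi i\Z$. Exponentiating a primitive on each component of $D$,
we obtain a holomorphic function $G_N$ with
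\[
\log|G_N|=N\alpha v-\sum\{Nx_j\}h_j .
\]
The last sum is bounded on $\supp\chi$, uniformly in $N$. For $N$ divisible
by $N_0$, consider the smooth section $\xi_N=\chi G_Ns_0^{N/N_0}$ of $L^N$.
Recall that $\Phi\ge c$ on $\supp d\chi$, that $\Phi=0$ on $F$, and that
$0\le\rho\le R$ on $\Omega$. So \eqref{WEIGHT} gives, with $C$ independent
of $N$,
\begin{gather}
|\xi_N|\le Ce^{NW},\qquad|\dbar\xi_N|\le Ce^{N(W-tc)}\quad\text{on }X,
\label{XIUP}\\
|\xi_N|\ge C^{-1}e^{N(W-tc/3)}\quad\text{on }F .\label{XILOW}
\end{gather}

{\it Step 4: the correction.} For large $N$, the singular metric on
$L^N\otimes K_X^{-1}$ defined by $h^Ne^{-2NW}$ and $\omega^m$ has curvature
at least $\omega$. By the H\"ormander--Demailly estimate \cite{De}, there
is a section $\zeta_N$ with $\dbar\zeta_N=\dbar\xi_N$ and
\[
\int_X|\zeta_N|^2e^{-2NW}\omega^m\le
C\int_X|\dbar\xi_N|^2e^{-2NW}\omega^m\le Ce^{-2Ntc}.
\]
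The section $\sigma_N=\xi_N-\zeta_N$ is holomorphic. By \eqref{XIUP} and
$W\le f+\ep$, it satisfies $\int|\sigma_N|^2e^{-2N(f+\ep)}\omega^m\le C$.
As $f$ is continuous, the submean inequality on small balls of fixed radius
gives $|\sigma_N|\le Ce^{N(f+2\ep)}$ on $X$.

On a fixed neighborhood of $F$, $\zeta_N$ is holomorphic and $W$ is
continuous. The submean inequality therefore also gives
$|\zeta_N|\le Ce^{N(W-2tc/3)}$ on $F$. Comparing with \eqref{XILOW}, we
find that $|\sigma_N|\ge\frac12|\xi_N|$ on $F$ for large $N$. Since
$tc/3=\tau R$, this yields $|\sigma_N|\ge C^{-1}e^{N(u-\ep)}$ on $F$.

This proves the proposition for multiples of $N_0$. In each residue class
modulo $N_0$ that meets $\ncal_F$, fix one $n\in\ncal_F$ and one section in
$H_n(F)$. For large $N$ in that class, multiply this section by
$\sigma_{N-n}$. Since $f$ and $u|_F$ are bounded, only the constants $C$
change.
\end{proof}

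\subsection{Proof of Theorem \ref{HOLE}}

All limits are taken along $\ncal_F$. For a Borel set $\ccal\subset\tcal$
put
\[
\Gamma_N(\ccal)=\{s\in H_N(F):Z_s\in\ccal\}.
\]
By the definition of $I_F$, we have $\inf_OI_F=\inf_{O\cap\tcal_F}J$ for
every open $O$. In particular $\min I_F=c(F)$.

\medskip
{\it The upper bound.} First let $\ccal$ be closed and convex, and fix
$M>0$. Suppose that $\Gamma_N(\ccal)\cap\{\|s\|_K\le1\}$ has volume at
least $2e^{-Mr_N}$. Choose a compact subset $A$ carrying at least half of
this volume. The current $\theta_{u_A}$ is the mean of $Z_s$ over $A$, so
it lies in $\ccal$. By compactness there is one neighborhood of $F$ on
which no $s\in A$ has a zero, so $\theta_{u_A}\in\tcal_F$. Also $u_A\le0$
on $K$. Hence
\[
\ecal(u_A)\le-J(\theta_{u_A})\le-\inf_{\ccal\cap\tcal_F}J
\le-\inf_\ccal I_F .
\]
Apply Proposition \ref{ENTROPY} and Lemma \ref{TRANSFER}, and let
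$M\to\infty$. The result is
\begin{equation}\label{HOLEUP}
\limsup r_N^{-1}\log\gamma_N(\Gamma_N(\ccal))\le-\inf_\ccal I_F .
\end{equation}
Now let $\ccal$ be any closed set, and let $a<\inf_\ccal I_F$. Each point
of $\ccal$ has a closed convex neighborhood in $\tcal$ on which $I_F>a$,
and finitely many of these cover $\ccal$. Thus \eqref{HOLEUP} holds for all
closed sets.

\medskip
{\it The lower bound.} Let $O$ be open, and let $\theta_u\in O\cap\tcal_F$
have finite energy. Take continuous $f_j\downarrow u$. Since $u$ is smooth
near $F$, we can arrange that $f_j=u$ on $F$ by patching $f_j$ with $u$ by
means of a fixed cutoff function. Fix $f=f_j$ with $j$ so large that
$\theta_{\hat f}\in O$. By Proposition \ref{VOLUME}(b), for all small
$\delta>0$,
\begin{equation}\label{GAP}
\limsup\Lambda_N\{s\in B_N(f)\setminus\{0\}:Z_s\notin O\}
<\ecal(\hat f)-4\delta .
\end{equation}
Apply Proposition \ref{APPROX} with $\ep=\delta$, and multiply the sections
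by $e^{-2\delta N}$. We obtain $\sigma_N$ with
\[
|\sigma_N|\le e^{N(f-\delta)}\ \text{ on }X,\qquad
|\sigma_N|\ge e^{N(f-3\delta)}\ \text{ on }F .
\]
For large $N$ the triangle inequality shows that
\[
A_N:=\sigma_N+B_N(f-4\delta)\subset H_N(F)\cap B_N(f).
\]
Lebesgue measure is translation invariant, so
$\Lambda_N(A_N)\to\ecal(\hat f)-4\delta$ by (F5). By \eqref{GAP}, this
limit is unchanged if we remove from $A_N$ the sections with $Z_s\notin O$.
Lemma \ref{TRANSFER} now gives
\[
\liminf r_N^{-1}\log\gamma_N(\Gamma_N(O))\ge
\ecal(\hat f)-4\delta-\max_Kf .
\]
Let $\delta\to0$ and then $j\to\infty$. By \eqref{DECR}, the right side
tends to $-J(\theta_u)$. Therefore
\begin{equation}\label{HOLELOW}
\liminf r_N^{-1}\log\gamma_N(\Gamma_N(O))\ge-\inf_OI_F .
\end{equation}
Taking $\ccal=O=\tcal$ in \eqref{HOLEUP} and \eqref{HOLELOW} gives the rate
of the hole probability. Dividing by that probability gives the conditional
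LDP.

\medskip
{\it Uniqueness of the minimizer.} For potentials of finite energy, Aubin's
functionals are
\begin{align*}
\mathsf I(u,w)&=\int_X(u-w)\,(\MA(w)-\MA(u)),\\
\mathsf J_w(u)&=\ecal(w)-\ecal(u)+\int_X(u-w)\,\MA(w).
\end{align*}
We need two inequalities from \cite[\S1.4 and Lemma 1.9]{BBEGZ}. With
$\beta=2^{1-m}$, and with $\omega=\theta_\psi$ a fixed K\"ahler form, they
read
\begin{gather}
0\le\mathsf J_w(u)\le\mathsf I(u,w)\le(m+1)\,\mathsf J_w(u),\label{IJ}\\
\|d(u-w)\|_{L^2(\omega)}^2\le C\,\mathsf I(u,w)^\beta
\big(\mathsf I(u,\psi)^{1-\beta}+\mathsf I(w,\psi)^{1-\beta}\big).
\label{GRADIENT}
\end{gather}

Let $T$ and $T'$ minimize $I_F$. There are sequences $\theta_{u_j}\to T$
and $\theta_{u_j'}\to T'$ in $\tcal_F$ along which $J\to c(F)$. Normalize
them by $\max_Ku_j=\max_Ku_j'=0$, and put $w_j=\frac12(u_j+u_j')$. Then
$\theta_{w_j}\in\tcal_F$ and $w_j\le0$ on $K$, so $\ecal(w_j)\le-c(F)$.
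Hence
\[
0\le\mathsf J_{w_j}(u_j)+\mathsf J_{w_j}(u_j')
=2\ecal(w_j)-\ecal(u_j)-\ecal(u_j')\longrightarrow0,
\]
and $\mathsf I(u_j,w_j)\to0$ by \eqref{IJ}. The functions $u_j$ and $w_j$
lie below $V_K$, and their energies are bounded. So $\mathsf I(u_j,\psi)$
and $\mathsf I(w_j,\psi)$ are bounded, again by \eqref{IJ}. Now
\eqref{GRADIENT} shows that $d(u_j-u_j')=2\,d(u_j-w_j)\to0$ in $L^2$. Thus
$T=T'$, and Theorem \ref{HOLE} is proved. \qed

\begin{thebibliography}{BBEGZ}

\bibitem[BT]{BT} E. Bedford and B. A. Taylor, A new capacity for
plurisubharmonic functions, Acta Math. 149 (1982).

\bibitem[BBn]{BBn} R. Berman and B. Berndtsson, Real Monge--Amp\`ere
equations and K\"ahler--Ricci solitons on toric log Fano varieties, Ann.
Fac. Sci. Toulouse Math. 22 (2013).

\bibitem[BB]{BB} R. Berman and S. Boucksom, Growth of balls of holomorphic
sections and energy at equilibrium, Invent. Math. 181 (2010).

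\bibitem[BBEGZ]{BBEGZ} R. Berman, S. Boucksom, P. Eyssidieux, V. Guedj and
A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log
Fano varieties, J. Reine Angew. Math. 751 (2019); arXiv:1111.7158.

\bibitem[BBGZ]{BBGZ} R. Berman, S. Boucksom, V. Guedj and A. Zeriahi, A
variational approach to complex Monge--Amp\`ere equations, Publ. Math.
IH\'ES 117 (2013).

\bibitem[BL]{BL} T. Bloom and N. Levenberg, Random polynomials and
pluripotential-theoretic extremal functions, arXiv:1304.4529.

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi,
Monge--Amp\`ere equations in big cohomology classes, Acta Math. 205 (2010).

\bibitem[Bu]{Bu} R. Butez, Large deviations for the empirical measure of
random polynomials: revisit of the Zeitouni--Zelditch theorem,
arXiv:1509.09136.

\bibitem[BZ]{BZ} R. Butez and O. Zeitouni, Universal large deviations for
Kac polynomials, arXiv:1607.02392.

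\bibitem[De]{De} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur
$\dbar$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une
vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15
(1982).

\bibitem[DGW]{DGW} T.-C. Dinh, S. Ghosh and H. Wu, Hole event for random
holomorphic sections on compact Riemann surfaces, arXiv:2402.11672.

\bibitem[DG]{DG} F. Docquier and H. Grauert, Levisches Problem und
Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten, Math. Ann.
140 (1960).

\bibitem[DS]{DS} J. Duval and N. Sibony, Polynomial convexity, rational
convexity, and currents, Duke Math. J. 79 (1995).

\bibitem[FZ]{FZ} R. Feng and S. Zelditch, Large deviations for zeros of
$P(\phi)_2$ random polynomials, arXiv:1009.5142.

\bibitem[GN]{GN} S. Ghosh and A. Nishry, Gaussian complex zeros on the hole
event: the emergence of a forbidden region, Comm. Pure Appl. Math. 72
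(2019).

\bibitem[GhZ]{GhZ} S. Ghosh and O. Zeitouni, Large deviations for zeros of
random polynomials with i.i.d. exponential coefficients, Int. Math. Res.
Not. (2016).

\bibitem[Gu]{Gu} V. Guedj, Approximation of currents on complex manifolds,
Math. Ann. 313 (1999).

\bibitem[GZ]{GZ} V. Guedj and A. Zeriahi, Intrinsic capacities on compact
K\"ahler manifolds, J. Geom. Anal. 15 (2005).

\bibitem[MV]{MV} G. Marinescu and D.-V. Vu, A survey on asymptotic
equilibrium distribution of zeros of random holomorphic sections,
arXiv:2504.15083.

\bibitem[Ni]{Ni} A. Nishry, Asymptotics of the hole probability for zeros
of random entire functions, Int. Math. Res. Not. (2010).

\bibitem[SZ]{SZ} B. Shiffman and S. Zelditch, Distribution of zeros of
random and quantum chaotic sections of positive line bundles, Comm. Math.
Phys. 200 (1999).

\bibitem[SZZ]{SZZ} B. Shiffman, S. Zelditch and S. Zrebiec, Overcrowding
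and hole probabilities for random zeros on complex manifolds, Indiana Univ.
Math. J. 57 (2008).

\bibitem[ST]{ST} M. Sodin and B. Tsirelson, Random complex zeroes, III.
Decay of the hole probability, Israel J. Math. 147 (2005).

\bibitem[WX]{WX} H. Wu and S.-Y. Xie, Hole probabilities of random zeros on
compact Riemann surfaces, arXiv:2406.19114.

\bibitem[ZZ]{ZZ} O. Zeitouni and S. Zelditch, Large deviations of empirical
measures of zeros of random polynomials, Int. Math. Res. Not. (2010).

\bibitem[Z1]{Z1} S. Zelditch, Szeg\H o kernels and a theorem of Tian, Int.
Math. Res. Not. (1998).

\bibitem[Z2]{Z2} S. Zelditch, Large deviations of empirical measures of
zeros on Riemann surfaces, arXiv:1101.0417.

\bibitem[Zh]{Zh} J. Zhu, Hole probabilities of $SU(m+1)$ Gaussian random
polynomials, arXiv:1404.0050.

\end{thebibliography}

\end{document}
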